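\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{defi}{Definition}

\def\R{\mathbb{R}}
\def\Td{\mathbb{T}^d}
\def\div{\operatorname{div}}
\def\gap{\operatorname{gap}}
\def\br{\operatorname{br}}
\def\Lip{\operatorname{Lip}}
\def\diam{\operatorname{diam}}
\def\one{\mathbf{1}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cW{\mathcal{W}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\numberwithin{equation}{section}

\title[Purely Eulerian non-uniqueness]{Purely Eulerian non-uniqueness for the transport equation in the sharp range of exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

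\begin{abstract}
We construct continuous incompressible vector fields $u\in C_tW^{1,\tilde p}_x$ on $\Td$ which have exactly one trajectory through \emph{every} point, but for which the transport equation has a nonzero solution $\rho\in C_tL^p_x$ with zero initial datum. This is possible if $1/\tilde p+(d-1)/(dp)>1$ or $(p,\tilde p)=(1,d)$, that is, for all finite exponents not covered by the known uniqueness theorems. For signed measure solutions, the same happens with any concave modulus of continuity that violates the Osgood condition. This answers, for continuous fields, a question of Ambrosio and Bernard.
\end{abstract}

\maketitle

\section{Introduction}

We study the relation between the incompressible transport equation
\begin{equation}\label{eq:pde}
\partial_t\rho+\div(\rho u)=0,\qquad \div u=0,
\end{equation}
on $[0,1]\times\Td$, and the equation of its characteristics
\begin{equation}\label{eq:ode}
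\dot\gamma(t)=u(t,\gamma(t)).
\end{equation}
We say that a continuous field $u$ \emph{has unique trajectories} if, for every $(t_0,x_0)$, exactly one solution of \eqref{eq:ode} on $[0,1]$ satisfies $\gamma(t_0)=x_0$. No exceptional null set is allowed. The flow of an incompressible field with unique trajectories is a continuous family of measure preserving homeomorphisms, and it is the limit of the flows of every uniformly convergent smooth approximation of $u$. Our main result shows that these properties do not improve the uniqueness theory of \eqref{eq:pde} in Sobolev spaces.

\begin{thm}\label{thm:main}
Let $d\ge2$ and $p,\tilde p\in[1,\infty)$. Assume that either
\begin{equation}\label{eq:range}
\frac1{\tilde p}+\frac{d-1}{dp}>1
\end{equation}
or $(p,\tilde p)=(1,d)$. Then there is a continuous incompressible field $u\in C_tW^{1,\tilde p}_x$ with unique trajectories for which \eqref{eq:pde} has a nonzero distributional solution $\rho\in C_tL^p_x$ with $\rho(0)=0$.
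\end{thm}

Here $C_tL^p_x$ stands for $C([0,1];L^p(\Td))$, and similarly for other spaces.

\begin{rem}
The range is optimal. Colombo and Sorella \cite[Theorem 1.1]{CS} and Huysmans \cite[Theorem 1.1]{H} proved that, for all other pairs $(p,\tilde p)$, solutions in $L^\infty_tL^p_x$ are unique for every incompressible $u\in L^1_tW^{1,\tilde p}_x$. Thus, for continuous incompressible fields in $C_tW^{1,\tilde p}_x$, uniqueness of trajectories implies uniqueness in $C_tL^p_x$ only for those exponents for which uniqueness holds without it.
\end{rem}

\subsection{Background}

For a Lipschitz field, every solution of \eqref{eq:pde} is carried by the flow of \eqref{eq:ode}. For rougher fields there are two natural questions.
\begin{enumerate}[(a)]
\item For which $(p,\tilde p)$ are solutions $\rho\in L^\infty_tL^p_x$ unique when $u\in L^1_tW^{1,\tilde p}_x$?
\item When uniqueness fails, is the failure always caused by branching of trajectories?
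\end{enumerate}

Question (a) is now understood. DiPerna and Lions \cite{DL} proved uniqueness for $1/p+1/\tilde p\le1$. The first counterexamples are due to Modena and Sz\'ekelyhidi \cite{MSz1,MSz2}. Modena and Sattig \cite{MS} extended them to $1/p+1/\tilde p>1+1/d$, with a continuous field if $p=1$; see \cite{CCK} for a further extension by convex integration. Bru\`e, Colombo and De Lellis \cite{BCD} proved uniqueness of nonnegative solutions when the inequality in \eqref{eq:range} is strictly reversed. Bru\`e, Colombo and Kumar \cite{BCK} constructed counterexamples in the whole range \eqref{eq:range}. The papers \cite{CS,H} removed the sign condition from the uniqueness theorem and included the case of equality, except for $(p,\tilde p)=(1,d)$. On that pair see \cite[Remark 1.2]{CS} and \cite[Conjecture 1.4]{H}.

For nonnegative solutions the answer to (b) is yes. By Ambrosio's superposition principle (see \cite{AC}), a nonnegative measure solution with bounded velocity is the image of a measure on the set of trajectories. Unique trajectories therefore give uniqueness of nonnegative solutions.

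For signed solutions, Ambrosio and Bernard \cite{AB} proved uniqueness among bounded families of measures when $u$ is bounded and has a modulus of continuity $\omega$ with
\begin{equation}\label{eq:osgood}
\int_0^1\frac{ds}{\omega(s)}=\infty .
\end{equation}
They asked whether a unique flow of homeomorphisms would be enough. Bonicatto and Gusev \cite{BG} gave measure valued counterexamples with bounded, discontinuous fields. To our knowledge, the question has remained open for continuous fields, and also for incompressible Sobolev fields.

\subsection{Non-uniqueness without branching and our contribution}

The examples of \cite{MSz1,MS} were presented as Eulerian phenomena, because their fields have a unique regular Lagrangian flow. That notion, however, only selects one trajectory for almost every point. It was found in \cite{BCD} that convex integration also produces positive solutions, so that trajectories can branch from a set of positive measure; see also \cite{PS,K}. The counterexamples of \cite{BCK}, and those of \cite{CK} for non-Osgood moduli, have branching trajectories as well. Colombo and Sorella \cite[Theorem 1.5]{CS} recently constructed a signed solution in $L^\infty_tL^1_x$, for $\tilde p<d$, which is not a superposition of trajectories. Their field consists of copies of the field of \cite{BCK}, so its trajectories branch too.

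Theorem \ref{thm:main} shows that purely Eulerian non-uniqueness exists, and that it occurs for every pair of exponents for which uniqueness fails. We prove a more precise statement: for one field, whose flow returns to the identity, solutions can be steered to any bounded state with the correct mean.

\begin{thm}\label{thm:general}
Let $d,p,\tilde p$ be as in Theorem \ref{thm:main} and let $\alpha\in(0,1)$. There is a continuous incompressible field $u\in C_tW^{1,\tilde p}_x$ such that:
\begin{enumerate}[(i)]
\item $u$ has unique trajectories, and each of them satisfies $\gamma(1)=\gamma(0)$;
\item for all $\bar\rho\in L^p(\Td)$ and all $f\in L^\infty(\Td)$ with zero mean, \eqref{eq:pde} has a solution $\rho\in C_tL^p_x$ with $\rho(0)=\bar\rho$ and $\rho(1)=\bar\rho+f$;
\item if \eqref{eq:range} holds, then $u\in C_tC^\alpha_x$.
\end{enumerate}
\end{thm}

Theorem \ref{thm:main} is the case $\bar\rho=0$, $f\neq0$. The resulting solution is not a superposition of trajectories, even with signed weights, since each trajectory is determined by its initial point. It is also unbounded from above and from below. Otherwise $C+\rho$ or $C-\rho$ would be a nonconstant nonnegative solution with constant datum. In particular $p=\infty$ cannot be included.

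\subsection{Some comments on the method used in the proof}

Consider the task of creating a dipole $\delta_a-\delta_b$ out of nothing. We can bring $a$ and $b$ close together by a smooth flow, create the short dipole, and reverse the flow. Repeating this at smaller and smaller scales creates the dipole, but it also allows a trajectory to travel from $b$ to $a$.

To prevent this, we write the dipole as a chain of $m$ short dipoles and create the links in a few rounds, with no neighbouring links in the same round. The equation \eqref{eq:pde} is linear, so it adds up the links in any order. A trajectory can use at most one link per round. If $e$ is the largest displacement of a trajectory, this gives
\[
e\le\frac Cm\,e ,
\]
and hence $e=0$. For $C$ to be independent of $m$, the smooth flows must amplify the displacement of a trajectory no more than they amplify the dipole. Lemmas \ref{lem:piston} and \ref{lem:chain} are designed for this purpose.

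Several ingredients come from earlier work. The cascade of concentrated cubes, its asynchronous execution and the use of a fixed point follow \cite{K,BCK}. The travelling profile of Lemma \ref{lem:piston} is related to the space-time Mikado fields of \cite{MS}. The order of the links is suggested by the forward-backward characteristics of \cite{AB,CC}. The new ingredients are the mechanism which closes all trajectories and the building blocks which make it compatible with the sharp exponents.

\subsection{Extension to non-Osgood moduli and to steady fields}

The same mechanism shows that the theorem of Ambrosio and Bernard is sharp even among fields with unique trajectories.

\begin{thm}\label{thm:osgood}
Let $d\ge1$. Let $\omega:[0,\infty)\to[0,\infty)$ be continuous, concave and nondecreasing, vanishing only at $0$, and suppose that \eqref{eq:osgood} fails. Then there is a continuous, compactly supported field $u$ on $[0,1]\times\R^d$, incompressible if $d\geq 2$, such that:
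\begin{enumerate}[(i)]
\item $|u(t,x)-u(t,y)|\le\omega(|x-y|)$, and $u$ has unique trajectories;
\item $\partial_t\mu+\div(u\mu)=0$ has a weakly-$*$ continuous solution with $\sup_t|\mu_t|(\R^d)<\infty$, $\mu_0=0$ and $\mu_1=\delta_a-\delta_b$ for some $a\ne b$.
\end{enumerate}
\end{thm}

Here the solutions are measures. We do not claim integrable solutions for every such $\omega$.

\begin{rem}
There are also steady examples on $\mathbb T^{d+1}$, $d\ge2$. Run the field of Theorem \ref{thm:general} twice, creating first $f\neq0$ and then $-f$, and regard time as a periodic variable $s$. The field $(u,1)$ is continuous, incompressible and autonomous, with unique trajectories, and $\rho$ is a steady $L^p$ solution. Since $\|\rho(s,\cdot)\|_{L^p}$ is continuous and not constant, $\rho$ is not invariant under the flow. It therefore differs from the Lagrangian solution with the same datum.
\end{rem}

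\subsection{Notations}
\begin{itemize}
\item From now on $d\ge 2$, except in Section \ref{sec:osgood}. We write $q=\tilde p$, $1/p+1/p'=1$ and $x=(x_1,x')\in\R\times\R^{d-1}$.
\item $Q=[0,1]^d$, $\Omega=[-10,10]^d$, $Q^-=[-2,-1]\times[0,1]^{d-1}$ and $Q^+=[1,2]\times[0,1]^{d-1}$. The \emph{reference dipole} is $D=\one_{Q^+}-\one_{Q^-}$.
\item $\Theta_{y,r}=r^{-d}\one_{y+[-r/2,r/2]^d}$, and $y_0$ is the center of $Q$. Functions on $Q$ are extended by zero.
\item $|v|_q=\sup_t\|\nabla v(t)\|_{L^q}$, $[v]_\alpha=\sup_t[v(t)]_{C^\alpha}$ and $\|\rho\|=\sup_t\|\rho(t)\|_{L^p}$.
\end{itemize}

\section{Main Proposition and proof of the theorem}

\begin{defi}
A \emph{field} is a continuous map $v:[0,1]\times\R^d\to\R^d$ which vanishes at $t=0,1$ and for $x$ outside a compact set $K$. We then say that $v$ is supported in $K$. A \emph{loop} is a field with unique trajectories, all of which are closed, meaning that $\gamma(1)=\gamma(0)$.
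\end{defi}

By Peano's theorem, local trajectories of a field exist and extend to $[0,1]$. If they are unique, the Arzel\`a--Ascoli theorem shows that the flow $X_t$ is a continuous family of homeomorphisms and the uniform limit of the flows of the mollified fields. If moreover $\div v=0$, then $X_t$ preserves Lebesgue measure. For $f\in L^p$, the function $f\circ X_t^{-1}$ is then a solution of \eqref{eq:pde} in $C_tL^p_x$ with constant norm.

\begin{prop}\label{prop:main}
Under the assumptions of Theorem \ref{thm:general} there is an incompressible loop $g\in C_tW^{1,q}_x$ supported in $Q$, with $g\in C_tC^\alpha_x$ if \eqref{eq:range} holds, which has the following property. For every $f\in L^\infty(Q)$ with zero mean there is a solution $\rho\in C_tL^p_x$ of $\partial_t\rho+\div(\rho g)=0$ on $\R^d$, supported in $Q$, with $\rho(0)=0$ and $\rho(1)=f$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:general}, assuming Proposition \ref{prop:main}]
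Let $u$ be the periodization of $g$. The points of $\partial Q$ are at rest for $g$, so by uniqueness a trajectory of $g$ through an interior point of $Q$ stays in the interior. A trajectory of $u$ which meets an open period cube is thus a translate of a trajectory of $g$. Any other trajectory stays on the faces of the cubes, where $u=0$, and is constant. This proves (i), and (iii) is clear. For (ii), add $\bar\rho\circ X_t^{-1}$ to the periodization of $\rho$ and recall that $X_1$ is the identity.
\end{proof}

We prove Proposition \ref{prop:main} under \eqref{eq:range} in Sections \ref{sec:tools}--\ref{sec:proof}, and for $(p,q)=(1,d)$ in Section \ref{sec:endpoint}.

\section{Technical tools}\label{sec:tools}

\subsection{Operations on fields}
A \emph{move} is a field which is Lipschitz in $x$, uniformly in $t$. If $z$ is a move with time-one map $Z$, the move $\bar z(t)=-z(1-t)$ has time-one map $Z^{-1}$. We use four operations.
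\begin{itemize}
\item \emph{Rescaling.} If $Sx=x_0+rOx$ with $O$ orthogonal, set $v^S(t,Sx)=rOv(t,x)$. Then
\[
|v^S|_q=r^{d/q}|v|_q,\qquad [v^S]_\alpha=r^{1-\alpha}[v]_\alpha,\qquad\|v^S\|_\infty=r\|v\|_\infty .
\]
\item \emph{Disjoint sum.} If finitely many fields $v_i$ are supported in pairwise disjoint compact sets $K_i$, then
\[
\Big|\sum v_i\Big|_q^q\le\sum|v_i|_q^q,\qquad \Big[\sum v_i\Big]_\alpha\le2\max[v_i]_\alpha,\qquad \Big\|\sum v_i\Big\|_\infty=\max\|v_i\|_\infty.
\]
\item \emph{Concatenation.} The field $\langle v_1,\dots,v_k\rangle$ equals $kv_i(kt-i+1)$ on the $i$-th \emph{slot} $[(i-1)/k,i/k]$. Each of its three norms is $k$ times the largest corresponding norm of the $v_i$.
\item \emph{Conjugation} by a move $z$: $[z;v]=\langle z,v,\bar z\rangle$.
\end{itemize}

\subsection{Closing of trajectories}
For a field $v$ define
\[
\gap(v)=\sup_\gamma|\gamma(1)-\gamma(0)|,\qquad
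\br(v)=\sup_{\gamma_1(0)=\gamma_2(0)}\ \max_t|\gamma_1(t)-\gamma_2(t)| ,
\]
where the suprema run over all trajectories.

\begin{lem}\label{lem:gap}
\begin{enumerate}[(i)]
\item If $v$ is supported in $K$, a trajectory either stays in $K$ or is constant. In particular $\gap(v),\br(v)\le\diam K$.
\item Rescaling multiplies $\gap$ and $\br$ by $r$. For a disjoint sum, each of them is the maximum over the summands.
\item $\gap\langle v_1,\dots,v_k\rangle\le\sum\gap(v_i)$. If all $\gap(v_i)$ vanish, then $\br\langle v_1,\dots,v_k\rangle\le\max\br(v_i)$.
\item Let $v=\sum v_i$ be a disjoint sum, possibly with one term. A trajectory of $[z;v]$ starting in $Z^{-1}(K_i)$ ends in $Z^{-1}(K_i)$, at distance at most $\Lip(Z^{-1}|_{K_i})\gap(v_i)$ from its starting point. All other trajectories are closed. If $\gap(v)=0$, then $\br[z;v]\le\br(v)$.
\item A field $v$ is a loop if and only if $\gap(v)=\br(v)=0$. Hence all four operations preserve loops.
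\end{enumerate}
\end{lem}

\begin{proof}
A trajectory is locally constant while it is outside $K$. By continuity, if it is outside $K$ once, it is constant. This gives (i). For a disjoint sum, a trajectory which meets $K_i$ stays in $K_i$ by connectedness, which gives (ii).

The first claim in (iii) is the triangle inequality. If all gaps vanish, two trajectories with the same initial point agree at the beginning of each slot, which gives the second.

In (iv), the trajectory starting at $x$ reaches $Z(x)$, follows $v$ to some point $y$, and ends at $Z^{-1}(y)$. Either $y=Z(x)$, or both points lie in the same $K_i$ and $|y-Z(x)|\le\gap(v_i)$. If $\gap(v)=0$, branching can occur only in the middle slot.

For (v), suppose that $\gap(v)=\br(v)=0$ and $\gamma_1(t_0)=\gamma_2(t_0)$. The curve which follows $\gamma_1$ until $t_0$ and then $\gamma_2$ is a trajectory, hence closed. So $\gamma_1(0)=\gamma_2(1)=\gamma_2(0)$, and $\gamma_1=\gamma_2$. The converse is obvious.
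\end{proof}

\subsection{Operations on densities}
A \emph{density} is a compactly supported $\rho\in C([0,1];L^p(\R^d))$ with $\rho(0)=0$ and $\int\rho(t)=0$ for all $t$. We say that it \emph{creates} $\rho(1)$. It is not required to solve any equation. Its \emph{defect} with respect to a field $v$ is
\[
\cE(\rho)=\cE(\rho;v)=\sup_{t\in[0,1]}\ \sup_{\phi\in C^1,\,|\nabla\phi|\le1}\Big|\int\rho(t)\phi-\int_0^t\!\!\int\rho\,v\cdot\nabla\phi\Big| .
\]
Thus $\rho$ is a distributional solution if and only if $\cE(\rho)=0$. If $\rho$ is supported in $K$, the zero mean condition gives
\begin{equation}\label{eq:apriori}
\cE(\rho;v)\le(\diam K+\|v\|_\infty)\sup_t\|\rho(t)\|_{L^1}.
\end{equation}

Each operation on incompressible loops has a counterpart on densities. Defects are always taken with respect to the corresponding loop.
\begin{itemize}
\item $\rho^S(t,Sx)=\rho(t,x)$.
\item In a disjoint sum $\sum\rho_i$, each $\rho_i$ is supported in the same set $K_i$ as $v_i$.
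\item On the $i$-th slot, with $s=kt-i+1$ and $X^i$ the flow of $v_i$,
\[
\langle\rho_1,\dots,\rho_k\rangle(t)=\rho_i(s)+\sum_{l<i}\rho_l(1)\circ(X^i_s)^{-1}.
\]
This is continuous in time because $X^i_1$ is the identity.
\item For an incompressible move $z$, the density $[z;\rho]$ is zero on the first slot, equals $\rho(3t-1)$ on the second, and is the transport of $\rho(1)$ by $\bar z$ on the third.
\end{itemize}

\begin{lem}\label{lem:dens}
These operations are linear and have the following properties.
\begin{enumerate}[(i)]
\item $\|\rho^S\|=r^{d/p}\|\rho\|$ and $\cE(\rho^S)=r^{d+1}\cE(\rho)$.
\item For a disjoint sum, $\|\sum\rho_i\|^p\le\sum\|\rho_i\|^p$ and $\cE(\sum\rho_i)\le\sum\cE(\rho_i)$.
\item The concatenation creates $\sum\rho_i(1)$. Its defect is at most $\sum\cE(\rho_i)$ and its norm is at most $\sum\|\rho_i\|$. If all $\rho_i(1)$ vanish, its norm is $\max\|\rho_i\|$.
\item $[z;\rho]$ creates $\rho(1)\circ Z$ and has the same norm and defect as $\rho$.
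\end{enumerate}
\end{lem}

\begin{proof}
For (i), change variables and use the test function $r^{-1}\phi\circ S$. For (ii), note that $\rho_iv_l=0$ if $i\ne l$. In (iii) and (iv), the transported terms are exact solutions with constant norm, so they do not contribute to the defect.
\end{proof}

\subsection{A contraction lemma}

\begin{lem}\label{lem:contr}
Let $\mathcal X,\mathcal Y$ be nonempty complete metric spaces. Suppose that $F:\mathcal Y\to\mathcal X$ is $\Lambda_2$-Lipschitz and that $G:\mathcal X\times\mathcal Y\to\mathcal Y$ satisfies
\[
d_{\mathcal Y}(G(x,y),G(\tilde x,\tilde y))\le\max\big\{\Lambda_1d_{\mathcal X}(x,\tilde x),\tfrac12d_{\mathcal Y}(y,\tilde y)\big\},
\]
where $\Lambda_1>0$ and $\Lambda_1\Lambda_2\le1/4$. Then the system $x=F(y)$, $y=G(x,y)$ has a solution.
\end{lem}

\begin{proof}
The map $(F,G)$ contracts the metric $\max\{2\Lambda_1d_{\mathcal X},d_{\mathcal Y}\}$ by the factor $1/2$.
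\end{proof}

\section{The building blocks}\label{sec:blocks}

All fields in this section are incompressible.

\subsection{The piston}
The following move brings a distant cube next to $Q^+$. The essential point is (ii): near the two cubes, undoing the move stretches distances only by the order of the distance travelled.

\begin{lem}\label{lem:piston}
For $L\ge1$ there is a smooth move $z_L$ whose time-one map $Z_L$ satisfies, with $C=C(d,q,\alpha)$:
\begin{enumerate}[(i)]
\item $Z_L^{-1}(x)=x-Le_1$ on $Q^-$ and $Z_L^{-1}(x)=x$ on $Q^+$;
\item $\Lip(Z_L^{-1}|_\Omega)\le CL$;
\item $|z_L|_q+[z_L]_\alpha\le CL$, and $z_L$ is supported within distance $C$ of the segment from $-Le_1$ to $0$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $\zeta\in C^\infty_c(\R;[0,1])$ which equals $1$ on $[-10,0]$, is nonincreasing on $[0,\infty)$ and vanishes on $[1,\infty)$. Fix $V\in C_c^\infty(\R^{d-1};\R^{d-1})$ with $V(x')=x'/(d-1)$ near $[-10,10]^{d-1}$. Then
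\[
W(x)=\big(\zeta(x_1)\div V(x'),\,-\zeta'(x_1)V(x')\big)
\]
is divergence free. Let $\tau(t)$ increase smoothly from $-L$ to $0$, with $\tau'\le2L$ and $\tau'=0$ near $t=0,1$. Set
\[
z_L(t,x)=\tau'(t)\,W\big(x-(1+L^{-1})\tau(t)e_1\big).
\]
Thus the profile travels slightly faster than the fluid in its core. Property (iii) is clear.

Follow a trajectory backwards from $(\xi_0,x'_0)\in\Omega$, using the time $s=-\tau\in[0,L]$ and the coordinate $\xi=x_1+(1+L^{-1})s$. As long as $x'\in[-10,10]^{d-1}$, we have
\begin{equation}\label{eq:frame}
\frac{d\xi}{ds}=\kappa(\xi),\qquad\frac{dx'}{ds}=-\frac{\kappa'(\xi)}{d-1}\,x',\qquad\text{where }\ \kappa=1+L^{-1}-\zeta\in[L^{-1},2].
\end{equation}
The function $\kappa$ is nondecreasing on $[-10,\infty)$. So $\xi$ increases, $x'$ contracts, and \eqref{eq:frame} holds for all $s\in[0,L]$.

If $\xi_0\in[-2,-1]$, then $\xi=\xi_0+s/L\le0$ and the velocity is $e_1$ throughout. If $\xi_0\ge1$, the velocity is zero throughout. This proves (i).

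In general, with $\xi_1=\xi(L)$,
\[
Z_L^{-1}(\xi_0,x_0')=\big(\xi_1-L-1,\ \Gamma^{-1/(d-1)}x_0'\big),\qquad
\Gamma=\frac{\partial\xi_1}{\partial\xi_0}=\frac{\kappa(\xi_1)}{\kappa(\xi_0)}\in[1,2L].
\]
Moreover $|\partial_{\xi_0}\log\Gamma|=|\kappa'(\xi_1)-\kappa'(\xi_0)|/\kappa(\xi_0)\le CL$. Since $\Omega$ is convex, (ii) follows.
\end{proof}

\subsection{Exchange of mass between small cubes}
Fix an integer $n\ge6$. Call $y\in Q$ \emph{admissible} if each of its coordinates lies in $[\frac1{2n},1-\frac1{2n}]$ and differs from $\frac1n$ by at least $\frac1{2n}$. The centers of the cubes of the grid of mesh $1/n$ are admissible, and so are all points of $[\frac14,\frac34]^d$.

\begin{lem}\label{lem:exchange}
There is $r_*\in(0,\frac12)$, independent of $Y$, with the following property. Let $Y$ be a finite list of admissible points and let $r\le r_*$. Then there is an affine map $\cH$, from fields supported in $\Omega$ to fields supported in $Q$, such that, with $C=C(d,q,\alpha,\#Y)$:
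\begin{enumerate}[(i)]
\item $\cH(0)$ is smooth, $|\cH(0)|_q\le Cr^{d/q-1}$ and $[\cH(0)]_\alpha\le Cr^{-\alpha}$. The linear part of $\cH$ multiplies $|\cdot|_q$ by at most $Cr^{d/q}$ and $[\cdot]_\alpha$ by at most $Cr^{1-\alpha}$.
\item $\gap\cH(w)\le C\gap(w)$. If $\gap(w)=0$, then $\br\cH(w)\le r\br(w)$.
\item Let $w$ be a loop, and let $F=\sum_{y\in Y}a_y\Theta_{y,r}$ with $|a_y|\le1$ and $\sum a_y=0$. There is a linear map $\cH^F$, from densities supported in $\Omega$ to densities supported in $Q$, with
\[
\|\cH^F(\rho)\|\le Cr^{-d/p'}\|\rho\|,\qquad\cE(\cH^F(\rho);\cH(w))\le C\cE(\rho;w).
\]
If $\rho$ creates $D$, then $\cH^F(\rho)$ creates $F$.
\end{enumerate}
\end{lem}

\begin{proof}
Join $y_*=(\frac1n,\dots,\frac1n)$ to each $y\in Y$ by changing one coordinate at a time. This gives $d\,\#Y$ oriented segments. They are parallel to the axes, have length between $\frac1{2n}$ and $1$, and lie at distance at least $\frac1{2n}$ from $\partial Q$.

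For such a segment, from $y'$ to $y''$, put $L=|y''-y'|/r-3$. If $r_*$ is small, then $1\le L\le1/r$. Choose a similarity $S$ of ratio $r$ which maps $Q^--Le_1$ and $Q^+$ onto the coordinate cubes of side $r$ centered at $y'$ and $y''$, respectively. The field $[z_L;w]^S$ is supported within distance $Cr$ of the segment, hence in $Q$ if $r_*$ is small.

Let $\cH(w)$ be the concatenation of these fields. Then (i) follows from Lemma \ref{lem:piston}(iii) and scaling. By Lemmas \ref{lem:gap} and \ref{lem:piston}(ii),
\[
\gap\big([z_L;w]^S\big)\le CrL\gap(w)\le C\gap(w).
\]
Together with Lemma \ref{lem:gap}, this gives (ii).

Let $\cH^F(\rho)$ be the concatenation of the densities $a_yr^{-d}[z_L;\rho]^S$, where $y$ is the point of $Y$ to which the segment belongs. If $\rho$ creates $D$, this density creates $a_y(\Theta_{y'',r}-\Theta_{y',r})$, by Lemma \ref{lem:piston}(i). These functions add up to $\sum a_y(\Theta_{y,r}-\Theta_{y_*,r})=F$. The estimates follow from Lemma \ref{lem:dens}.
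\end{proof}

\subsection{The chain}
Let $m\geq2$, $N\ge16\cdot4^d$ and $M\ge\max\{m,N\}$ be integers. Define
\[
\sigma^d=2m^{-1}M^{1-d},\qquad k_0=3\cdot2^{d-1},
\]
and take $M$ so large that $\sigma\le1/2$. Let $\chi$ be the function on $Q$ equal to $1$ for $x_1<1/2$ and to $-1$ for $x_1>1/2$.

\begin{lem}\label{lem:chain}
There is an affine map $\cW$, from fields supported in $Q$ to fields supported in $\Omega$, such that:
\begin{enumerate}[(i)]
\item $\cW(0)$ is smooth. The linear part of $\cW$ multiplies $|\cdot|_q$, $[\cdot]_\alpha$ and $\|\cdot\|_\infty$ by at most $48k_0N^{1-1/q}$, $6k_0N\sigma^{1-\alpha}$ and $3k_0N\sigma$, respectively.
\item $\gap\cW(g)\le(2k_0/m)\gap(g)$. If $\gap(g)=0$, then $\br\cW(g)\le\sigma\br(g)$.
\item Let $g$ be a loop. There is a linear map $\cW^D$, from densities supported in $Q$ to densities supported in $\Omega$, such that $\cW^D(\eta)$ creates $D$ whenever $\eta$ creates $\chi$. It satisfies
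\[
\cE(\cW^D(\eta);\cW(g))\le8m\sigma\,\cE(\eta;g),
\]
and $\|\cW^D(\eta)\|\le16mN^{-1/p}\|\eta\|$ if $\eta(1)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: the links.} Cut $[-2,2]$ into consecutive closed intervals $I_1,\dots,I_{4m}$ of length $1/m$. Cut $[0,1]^{d-1}$ into closed cubes $\Sigma_k$ of side $1/M$, with $k\in\{1,\dots,M\}^{d-1}$. Consider the boxes
\[
R=(I_i\cup I_{i+1})\times\Sigma_k,\qquad 1\le i<4m .
\]
Each has volume $\sigma^d$, and their volumes add up to at most $8$. Let $D_i$ be the value of $D$ on $I_i\times[0,1]^{d-1}$, and put
\[
a_R=D_1+\dots+D_i,\qquad\chi_R=\one_{I_i\times\Sigma_k}-\one_{I_{i+1}\times\Sigma_k}.
\]
Summation by parts gives
\begin{equation}\label{eq:links}
D=\sum_Ra_R\chi_R,\qquad|a_R|\le m .
\end{equation}
Sort the boxes into $k_0$ \emph{classes}, according to $i$ modulo $3$ and $k$ modulo $2$. The closed boxes of one class are pairwise disjoint. Split each class into $N$ \emph{batches} of at most $8mM^{d-1}/N$ boxes. Each batch then has volume at most $16/N\le4^{-d}$.

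\emph{Step 2: packing a batch.} We claim that for each batch $\cB$ there is a smooth move $z_\cB$, supported in $\Omega$, whose time-one map $Z_\cB$ sends each $R\in\cB$ onto a cube of side $\sigma$ by a positive diagonal linear map followed by a translation.

First note that a smooth path of volume preserving affine maps acting on a box can be realized by a smooth incompressible move, supported in any given neighbourhood of the swept set. Indeed, the generator of the path is an affine divergence free field. It therefore equals $\div\Xi_t$ for a smooth antisymmetric matrix field $\Xi_t$, and it suffices to cut off $\Xi_t$.

Next, the region $[7,8]\times[0,1]^{d-1}$ contains at least $(4\sigma)^{-d}\ge\#\cB$ target cubes of side $\sigma$, placed on a grid of mesh $2\sigma$. Treat the boxes of $\cB$ one at a time, in decreasing order of $i$, and fill the targets in decreasing order of $x_1$. Slide the box along $e_1$ until its center has $x_1=4$. Deform it there into a cube by diagonal maps of determinant one. Translate it in $x'$ to face its target, and slide it along $e_1$ into place. The swept set is compact, lies in the interior of $\Omega$, and does not meet the current position of any other box. This proves the claim. The norms of $z_\cB$ will play no role.

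\emph{Step 3: the field.} Let $S_R$ be the homothety of ratio $\sigma$ from $Q$ onto $Z_\cB(R)$. Define $\cW(g)$ as the concatenation of the $k_0N$ fields
\[
\Big[z_\cB;\ \sum_{R\in\cB}g^{S_R}\Big],
\]
\emph{with the batches of each class listed consecutively}. Then (i) follows from the rules of Section \ref{sec:tools} and the bound $\#\cB\,\sigma^d\le16/N$.

On $Z_\cB(R)$, the map $Z_\cB^{-1}$ has Lipschitz constant $2/(m\sigma)$. By Lemma \ref{lem:gap}(iv), the slot of $\cB$ returns every point outside the boxes of $\cB$ to its position. It takes a point of $R\in\cB$ to a point of the same box, at distance at most $(2/m)\gap(g)$. The boxes of a class are disjoint, and each belongs to one batch. So during the slots of one class, a trajectory is displaced at most once. Summing over the classes gives the first claim in (ii). The second follows from Lemma \ref{lem:gap}.

\emph{Step 4: the density.} Let $\cW^D(\eta)$ be the concatenation of the densities $[z_\cB;\sum_{R\in\cB}a_R\eta^{S_R}]$. Since $\chi\circ S_R^{-1}\circ Z_\cB=\chi_R$, the identity \eqref{eq:links} shows that it creates $D$ if $\eta$ creates $\chi$. By Lemma \ref{lem:dens}, its defect is at most $\sum_Rm\sigma^{d+1}\cE(\eta)\le8m\sigma\cE(\eta)$. If $\eta(1)=0$, its norm is at most $m(16/N)^{1/p}\|\eta\|$.
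\end{proof}

\section{Proof of the main proposition}\label{sec:proof}

In this section we assume \eqref{eq:range}.

\subsection{Choice of parameters}
Condition \eqref{eq:range} is equivalent to $d(p-1)(q-1)<d-q$. So there is $s>d(p-1)$ with $s(q-1)<d-q$. Take a large integer $\lambda$ and set $\beta=\lceil\lambda^{s/d}\rceil\ge2$ and $b=\beta^d$. For $\lambda$ large enough,
\begin{equation}\label{eq:lambda}
b^{-1/p}\lambda^{d/p'}\le\tfrac12,\qquad b^{1-1/q}\lambda^{1-d/q}\le\tfrac14 .
\end{equation}
This is the only use of \eqref{eq:range}. Next fix a multiple $n$ of $\beta$ with
\begin{equation}\label{eq:n}
n\ge2b,\qquad n\ge2\lambda^{d+1},\qquad4b\lambda^\alpha n^{\alpha-1}\le\tfrac12 .
\end{equation}

Below, $C_0\ge1$ is one constant, depending only on $d,p,q,\alpha,\lambda,b,n$, which is large enough for all the estimates taken from Lemma \ref{lem:exchange}. The remaining parameters are chosen in the following order.
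\begin{enumerate}
\item Fix an integer $m>4k_0C_0$.
\item Choose $J$ so large that $N=b^J\ge16\cdot4^d$, $\lambda^{-J}\le r_*$, and
\begin{equation}\label{eq:J}
48k_04^{-J}\le\frac1{4C_0},\qquad16m2^{-J}\le\frac1{4C_0}.
\end{equation}
\item Choose $M\geq\max\{m,N\}$ so large that
\begin{equation}\label{eq:M}
6k_0N\sigma^{1-\alpha}\lambda^{J\alpha}\le\frac1{4C_0},\qquad16mC_0\sigma<1 .
\end{equation}
\end{enumerate}

Divide $Q$ into $n^d$ closed cubes $c$ of side $1/n$. Let $y_c$ be the center of $c$, and let $S_c$ be the homothety of ratio $1/n$ from $Q$ onto $c$. Sorting the cubes by their indices modulo $\beta$ gives families $\cC_1,\dots,\cC_b$, each made of $n^d/b$ pairwise disjoint cubes.

For $j\ge J$ put
\[
B_j=\Theta_{y_0,\lambda^{-j}},\qquad r_j=n^{-1}\lambda^{-j-1}.
\]
Let $Y_j$ list the points $y_c$ and the centers of the $(n\lambda)^d$ cubes of side $r_j$ which tile the support of $B_j$. These points are admissible, and $\#Y_j$ does not depend on $j$. Let $\cH_j$ be the map of Lemma \ref{lem:exchange} for $Y_j$ and $r_j$.

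\subsection{Definition of the vector field}
We look for incompressible fields $w$, supported in $\Omega$, and $g_j$ for $j\ge J$, supported in $Q$, such that
\begin{equation}\label{eq:system}
w=\cW(g_J),\qquad
g_j=\Big\langle\cH_j(w),\ \sum_{c\in\cC_1}g_{j+1}^{S_c},\ \dots,\ \sum_{c\in\cC_b}g_{j+1}^{S_c}\Big\rangle .
\end{equation}
We work with fields in $C_t(W^{1,q}\cap C^\alpha)_x$. Set
\[
\|v\|_j=\max\big\{\lambda^{j(d/q-1)}|v|_q,\ \lambda^{-j\alpha}[v]_\alpha\big\}.
\]
We use the complete norm $\|w\|_0$ for $w$, and the complete norm $\sup_{j\geq J}\|g_j\|_j$ for the sequence $(g_j)$.

The right hand sides of \eqref{eq:system} are affine. Their values at zero have finite norm, by Lemmas \ref{lem:exchange}(i) and \ref{lem:chain}(i).

The second formula has $b+1\le2b$ slots. In the norm $\|\cdot\|_j$, the linear part of the first slot is at most $C_0\|w\|_0$. Each other slot contributes at most
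\[
\max\big\{2b^{1-1/q}\lambda^{1-d/q},\ 4bn^{\alpha-1}\lambda^\alpha\big\}\|g_{j+1}\|_{j+1}\le\tfrac12\|g_{j+1}\|_{j+1},
\]
by \eqref{eq:lambda} and \eqref{eq:n}. The linear part of the first formula is at most
\[
\max\big\{48k_0(b^{1-1/q}\lambda^{1-d/q})^J,\ 6k_0N\sigma^{1-\alpha}\lambda^{J\alpha}\big\}\|g_J\|_J\le\frac1{4C_0}\|g_J\|_J,
\]
by \eqref{eq:lambda}, \eqref{eq:J} and \eqref{eq:M}. Lemma \ref{lem:contr} therefore gives a solution of \eqref{eq:system}.

\subsection{Uniqueness of trajectories}\label{sec:unique}
Let $e=\sup_j\gap(g_j)$. This is at most $\sqrt d$ by Lemma \ref{lem:gap}(i). Lemmas \ref{lem:gap} and \ref{lem:exchange}(ii) give
\[
\gap(g_j)\le C_0\gap(w)+\frac bn\gap(g_{j+1}),
\]
so $e\le2C_0\gap(w)$. By Lemma \ref{lem:chain}(ii),
\[
e\le2C_0\gap(w)\le\frac{4k_0C_0}m\,e .
\]
Since $m>4k_0C_0$, all the gaps vanish. The same lemmas now give
\[
\br(w)\le\sigma\br(g_J),\qquad\br(g_j)\le\max\big\{r_j\br(w),\ n^{-1}\br(g_{j+1})\big\}.
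\]
These numbers are uniformly bounded and all the factors are at most $1/2$, so they vanish too. By Lemma \ref{lem:gap}(v), $w$ and all the $g_j$ are loops.

\subsection{Definition of the densities}
Let $\mathcal F$ be the unit ball of $L^\infty(Q)$. For $f\in\mathcal F$ let $f_c=(f\circ S_c)|_Q\in\mathcal F$. Since $B_{j+1}\circ S_c^{-1}=n^{-d}\Theta_{y_c,r_j}$, we have
\begin{equation}\label{eq:tree}
f-\Big(\int f\Big)B_j=F_{j,f}+\sum_c\Big(f_c-\Big(\int f_c\Big)B_{j+1}\Big)\circ S_c^{-1},
\end{equation}
where
\[
F_{j,f}=\sum_c\Big(\int_cf\Big)\Theta_{y_c,r_j}-\Big(\int f\Big)B_j .
\]
The function $F_{j,f}$ has the form required in Lemma \ref{lem:exchange}(iii), with the list $Y_j$.

Let $\mathcal X$ be the space of densities $\rho$ supported in $\Omega$ which create $D$. Let $\mathcal Y$ be the space of families $(\eta_{j,f})_{j\ge J,\,f\in\mathcal F}$ of densities supported in $Q$ such that
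\[
\eta_{j,f}\ \text{ creates }\ f-\Big(\int f\Big)B_j,\qquad\sup_{j,f}\lambda^{-jd/p'}\|\eta_{j,f}\|<\infty .
\]
With the distances given by $\|\cdot\|$ and by this weighted norm, both spaces are complete. They are nonempty, since they contain the densities which are linear in $t$. In parallel with \eqref{eq:system}, consider
\begin{equation}\label{eq:system2}
\begin{aligned}
\rho&=\cW^D(\eta_{J,\chi}),\\
\eta_{j,f}&=\Big\langle\cH_j^{F_{j,f}}(\rho),\ \sum_{c\in\cC_1}\eta_{j+1,f_c}^{S_c},\ \dots,\ \sum_{c\in\cC_b}\eta_{j+1,f_c}^{S_c}\Big\rangle .
\end{aligned}
\end{equation}
These expressions are defined because all the fields involved are loops. They map $\mathcal X\times\mathcal Y$ into itself, by \eqref{eq:tree}, the identity $\int\chi=0$, and Lemmas \ref{lem:dens}--\ref{lem:chain}.

The difference of two elements of $\mathcal X\times\mathcal Y$ vanishes at $t=1$. By Lemma \ref{lem:dens}(iii), we may thus estimate differences slot by slot. In the weighted norm, the first slot of the second formula has Lipschitz constant at most $C_0$. Each other slot has Lipschitz constant at most $b^{-1/p}\lambda^{d/p'}\le1/2$. The first formula has Lipschitz constant at most
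\[
16mN^{-1/p}\lambda^{Jd/p'}\le16m2^{-J}\le\frac1{4C_0}.
\]
Lemma \ref{lem:contr} gives a solution of \eqref{eq:system2}.

\subsection{Vanishing of the defect}
Let $E=\cE(\rho;w)$ and $E_j=\sup_f\cE(\eta_{j,f};g_j)$. By \eqref{eq:apriori} and the weighted bounds, $E<\infty$ and $E_j\le C\lambda^{j(d+1)}$ for some $C$ independent of $j$. Lemmas \ref{lem:dens} and \ref{lem:exchange}(iii) give
\[
E_j\le C_0E+n^d\,n^{-d-1}E_{j+1}.
\]
Iterating and using $n\ge2\lambda^{d+1}$, we obtain $E_J\le2C_0E$. On the other hand, Lemma \ref{lem:chain}(iii) gives $E\le8m\sigma E_J$. By \eqref{eq:M}, $E=E_J=0$.

Hence every $\eta_{J,f}$ solves the equation with the field $g=g_J$. If $\int f=0$, it creates $f$. By linearity, this proves Proposition \ref{prop:main} under \eqref{eq:range}. \qed

\section{The case $(p,\tilde p)=(1,d)$ and the proof of Theorem \ref{thm:osgood}}

\subsection{The critical pair}\label{sec:endpoint}
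Let $p=1$ and $q=d$. We now use $\|\cdot\|_\infty$ in place of $[\cdot]_\alpha$. Concentration no longer gains a power in $|\cdot|_d$, but a logarithm can still be gained.

\begin{lem}\label{lem:logpiston}
For $L\ge4$ there is a smooth incompressible move $z_L$, supported within distance $C\sqrt L$ of the segment from $-Le_1$ to $0$, which satisfies Lemma \ref{lem:piston}(i) and
\[
\Lip(Z_L^{-1}|_\Omega)\le CL\log L,\qquad\|z_L\|_\infty\le CL,\qquad|z_L|_d\le CL(\log L)^{1/d-1}.
\]
\end{lem}

\begin{proof}
Let $I=\lfloor\frac12\log_2L\rfloor$ and $W_I(x)=I^{-1}\sum_{i=0}^{I-1}W(2^{-i}x)$. This field is supported in $\{|x|\le C2^I\}$ and satisfies $|\nabla W_I|\le C/(I(1+|x|))$. Hence $\|\nabla W_I\|_{L^d}\le CI^{1/d-1}$.

Repeat the construction of Lemma \ref{lem:piston}, using the profile $W_I$ for $\tau\in[-L,-\sqrt L]$ and the profile $W$ for $\tau\in[-\sqrt L,0]$. Run each part on half of the time interval, with $\tau'$ vanishing near its ends and bounded by four times the distance to be covered. The bounds on $z_L$ and on its support follow.

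Backward trajectories from $\Omega$ obey \eqref{eq:frame} for $s\le\sqrt L$. Afterwards they obey the same system with $\kappa$ replaced by
\[
\kappa_I=1+L^{-1}-I^{-1}\sum_{i=0}^{I-1}\zeta(2^{-i}\,\cdot).
\]
This function is nondecreasing on $[-10,\infty)$, has uniformly bounded derivative, and satisfies $\kappa/I\le\kappa_I\le2$.

Points of $Q^-$ again keep $\xi\in[-2,0]$, where the velocity is $e_1$. Points of $Q^+$ have $\xi\ge\sqrt L\ge2^I$ when the profile changes, so they never move. This gives Lemma \ref{lem:piston}(i).

With $\xi_1=\xi(\sqrt L)$ and $\xi_2=\xi(L)$, we have $x'(L)=\Gamma^{-1/(d-1)}x'_0$, where
\[
\Gamma=\frac{\partial\xi_2}{\partial\xi_0}=\frac{\kappa(\xi_1)}{\kappa(\xi_0)}\,\frac{\kappa_I(\xi_2)}{\kappa_I(\xi_1)}\in[1,2IL].
\]
Finally,
\[
\partial_{\xi_0}\log\Gamma=\frac{\kappa'(\xi_1)-\kappa'(\xi_0)}{\kappa(\xi_0)}+\frac{\kappa(\xi_1)}{\kappa(\xi_0)}\,\frac{\kappa_I'(\xi_2)-\kappa_I'(\xi_1)}{\kappa_I(\xi_1)},
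\]
which is at most $CIL$ in absolute value.
\end{proof}

Use these moves in Lemma \ref{lem:exchange}. For small $r$ we have $r^{-1/2}\le L\le r^{-1}$, and the supports lie within distance $C\sqrt r$ of the segments. Statement (iii) and the bound on $\br$ are unchanged. The other estimates become
\begin{equation}\label{eq:logH}
|\cH(0)|_d\le C|\log r|^{1/d-1},\qquad\|\cH(0)\|_\infty\le C,\qquad\gap\cH(w)\le C|\log r|\gap(w),
\end{equation}
and the linear part of $\cH$ multiplies $|\cdot|_d$ and $\|\cdot\|_\infty$ by at most $Cr$.

\begin{proof}[Proof of Proposition \ref{prop:main} for $(p,q)=(1,d)$]
Let $\beta=2$ and $b=2^d$. Fix $A\ge2$ with $2(b/A)^{1-1/d}\le1/2$, and an even integer $n\ge4Ab$. The constant $C_0\geq1$ now depends only on $d,A,n$. For a small $\delta_0\le1/(8An)$, set
\[
m=\lceil8k_0C_0|\log\delta_0|\rceil,\qquad N=\lceil64\cdot4^dC_0m\rceil .
\]
Since $N=O(|\log\delta_0|)$, we can fix $\delta_0$ so small that \eqref{eq:logH} applies for $r\le\delta_0$ and $48k_0NC_0\delta_0\le1/4$. Then fix $M\geq\max\{m,N\}$ with $16mC_0\sigma<1$.

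We index the fields by $\delta\in(0,\delta_0]$. Put
\[
B_\delta=\Theta_{y_0,\delta},\qquad r=\delta^A/n,\qquad\delta'=r/\delta\in[\delta^A,\delta].
\]
Let $T$ be the homothety of ratio $\delta$ from $Q$ onto the support of $B_\delta$. Let $\cH_\delta$ correspond to $r$ and to the list made of $y_0$ and the points $y_c$. In place of \eqref{eq:system} we solve
\[
w=\cW(g_{\delta_0}),\qquad
g_\delta=\Big\langle g_{\delta'}^T,\ g_{\delta'}^T,\ \cH_\delta(w),\ \sum_{c\in\cC_1}g_{\delta^A}^{S_c},\ \dots,\ \sum_{c\in\cC_b}g_{\delta^A}^{S_c}\Big\rangle .
\]

\emph{The fields.} Use the norms $\max\{|w|_d,\|w\|_\infty\}$ and
\[
\sup_\delta\max\big\{|\log\delta|^{1-1/d}|g_\delta|_d,\ \|g_\delta\|_\infty\big\}.
\]
The value of the system at zero has finite norm, by \eqref{eq:logH}. There are $b+3\le2b$ slots. The first two have Lipschitz constant at most $2b\delta\le1/2$. The third has Lipschitz constant at most $Cr|\log\delta|\le C_0\delta_0$. The others have Lipschitz constant at most $\max\{2(b/A)^{1-1/d},2b/n\}\le1/2$. The map $\cW$ has Lipschitz constant at most $48k_0N$. So Lemma \ref{lem:contr} applies.

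\emph{The trajectories.} We have
\[
\gap(g_\delta)\le2\delta\gap(g_{\delta'})+C_0|\log\delta|\gap(w)+\frac bn\gap(g_{\delta^A}).
\]
The finite number $e=\sup_\delta\gap(g_\delta)/|\log\delta|$ therefore satisfies $e\le C_0\gap(w)+A(2\delta_0+b/n)e$. Hence
\[
e\le2C_0\gap(w)\le\frac{4k_0C_0|\log\delta_0|}m\,e\le\frac e2 .
\]
So all gaps vanish. Every copy of a field in the system is rescaled by a ratio at most $1/2$, so $\br$ vanishes as in Section \ref{sec:unique}. All the fields are loops.

\emph{The densities.} We look for a density $\rho$ creating $D$, and for densities $\eta_{\delta,f}$ creating $f-(\int f)B_\delta$, uniformly bounded in $C_tL^1_x$. Use \eqref{eq:system2}, with $\delta_0,\delta,\delta^A$ in place of $J,j,j+1$ and with
\[
F_{\delta,f}=\sum_c\Big(\int_cf\Big)\Theta_{y_c,r}-\Big(\int f\Big)\Theta_{y_0,r}.
\]
In each of the two additional slots place the density $-\frac12(\int f)\delta^{-d}\eta_{\delta',1}^T$, where the index $1$ is the constant function. Together these two slots create $(\int f)(\Theta_{y_0,r}-B_\delta)$, so the total created is $f-(\int f)B_\delta$.

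The Lipschitz constants are at most $1/2$ for the two additional slots, $C_0$ for the third, $1/b$ for the others, and $16m/N\le1/(4C_0)$ for $\cW^D$. Lemma \ref{lem:contr} gives a solution.

Let $E=\cE(\rho)$ and $E'=\sup_{\delta,f}\cE(\eta_{\delta,f})$. Both are finite by \eqref{eq:apriori}, and
\[
E'\le C_0E+(\delta_0+n^{-1})E',\qquad E\le8m\sigma E' .
\]
Thus $E'\le2C_0E\le16mC_0\sigma E'$, and $E'=0$. The field $g=g_{\delta_0}$ has the required properties.
\end{proof}

\subsection{Non-Osgood moduli}\label{sec:osgood}
In this section a density is a bounded, weakly-$*$ continuous curve of measures with zero total mass, compact support and zero initial value. Its norm is the supremum of the total variation, and transport means push-forward. The bound \eqref{eq:apriori} and Lemma \ref{lem:dens} hold with $p=1$ and the same proofs. Incompressibility is not needed for this, and the only rescalings we use are translations.

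\begin{proof}[Proof of Theorem \ref{thm:osgood}]
Write
\[
[v]_\omega=\sup_{t,\,x\neq y}\frac{|v(t,x)-v(t,y)|}{\omega(|x-y|)},\qquad\Phi(s)=\int_0^s\frac{dr}{\omega(r)},
\]
and let $U_s$ be the closed ball of radius $s$ about the origin. Set $m=16$. Given $\varepsilon>0$, choose $s_k>0$ for $k\geq0$ such that
\[
s_{k+1}\le\frac{s_k}{2m},\qquad\Phi(s_k)\le\varepsilon(12m)^{-k}.
\]

\emph{The moves.} Fix a smooth vector field $P$ supported in $U_3$ and equal to $(-x_1,x'/(d-1))$ on $U_2$. If $d\ge2$ we take it divergence free; if $d=1$ it equals $-x$ on $U_2$. Let $s(t)$ be a $C^1$ function decreasing from $s_k$ to $ms_{k+1}$, with $\dot s(0)=\dot s(1)=0$ and $|\dot s|\le2\Phi(s_k)\omega(s)$. It is obtained by prescribing $\Phi(s(t))$. Put
\[
z_k(t,x)=-\dot s(t)P\big(x/s(t)\big).
\]
Concavity gives $\omega(h)\ge\omega(s)\min\{h/s,1\}$, and therefore $[z_k]_\omega\le C\Phi(s_k)$.

A backward trajectory from $U_{2ms_{k+1}}$ stays in $U_{2s(t)}$, where $z_k$ is linear: the ratio $x_1/s$ is constant and $|x'|$ decreases. So on $U_{2ms_{k+1}}$ the inverse of the time-one map of $z_k$ is linear, with norm $s_k/(ms_{k+1})$. It sends $\pm ms_{k+1}e_1$ to $\pm s_ke_1$.

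\emph{The fields.} Let $D_k=\delta_{s_ke_1}-\delta_{-s_ke_1}$. For $i=1,\dots,m$, let $S_i$ be the translation by $(2i-1-m)s_{k+1}e_1$. Then
\[
\sum_i(S_i)_\#D_{k+1}=\delta_{ms_{k+1}e_1}-\delta_{-ms_{k+1}e_1}.
\]
The balls $S_i(U_{3s_{k+1}})$ lie in $U_{2ms_{k+1}}$. Those with the same index modulo $4$ are pairwise disjoint. List the indices class by class modulo $4$, and then repeat the list, obtaining $i_1,\dots,i_{2m}$. We want fields $w_k$ supported in $U_{3s_k}$ with
\[
w_k=\big[z_k;\ \langle w_{k+1}^{S_{i_1}},\dots,w_{k+1}^{S_{i_{2m}}}\rangle\big].
\]
The right hand side is affine in $w_{k+1}$, and its linear part multiplies $[\cdot]_\omega$ by $6m$. Iteration gives a uniformly convergent series solution, with
\[
[w_k]_\omega\le C\sum_{l\ge0}(6m)^l\Phi(s_{k+l})\le2C\varepsilon(12m)^{-k}.
\]
Fix $\varepsilon$ so that $2C\varepsilon\le1$.

\emph{The trajectories.} During each of the eight blocks of slots with a fixed residue modulo $4$, a trajectory is displaced at most once. By Lemma \ref{lem:gap},
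\[
\frac{\gap(w_k)}{s_k}\le\frac8m\,\frac{\gap(w_{k+1})}{s_{k+1}} .
\]
These ratios are at most $6$ and $8/m=1/2$, so they all vanish. Then $\br(w_k)\le\br(w_{k+l})\le6s_{k+l}$ for all $l$. Hence every $w_k$ is a loop.

\emph{The measures.} Consider bounded sequences of densities $\mu^k$, where $\mu^k$ is supported in $U_{3s_k}$ and creates $D_k$. The system
\[
\mu^k=\big[z_k;\ \langle\tfrac12(\mu^{k+1})^{S_{i_1}},\dots,\tfrac12(\mu^{k+1})^{S_{i_{2m}}}\rangle\big]
\]
maps this complete space into itself. By Lemma \ref{lem:dens}(iii) it is a contraction with factor $1/2$, so it has a solution.

The defects satisfy $\cE(\mu^k)\le m\,\cE(\mu^{k+1})$. On the other hand, \eqref{eq:apriori} gives
\[
\cE(\mu^k)\le C\big(s_k+[w_k]_\omega\,\omega(6s_0)\big)\le C(2m)^{-k}.
\]
Therefore $\cE(\mu^0)\le Cm^k(2m)^{-k}$ for every $k$, and $\cE(\mu^0)=0$. The pair $u=w_0$, $\mu=\mu^0$ proves the theorem.
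\end{proof}

\end{document}
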